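\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\sU}{\mathscr U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\er}{\mathfrak e}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\tP}{\widetilde P}
\newcommand{\tE}{\widetilde E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title{One force--one solution for the critical $2d$ stochastic heat flow}
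\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the one force--one solution principle for the critical two-dimensional stochastic heat flow on the whole plane, for every value of the coupling parameter. When the flow is started in the distant past from a measure of subexponential growth and is normalized by its local mass, it converges in probability to a random measure that does not depend on the initial condition. As a consequence, the flow modulo multiplicative constants has exactly one invariant law on this class of measures, and any two solutions synchronize.
\end{abstract}

\section{Introduction and main results}

The Kardar--Parisi--Zhang equation \cite{KPZ86}
\begin{align}
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\dot{\mathcal W}\tag{KPZ}
\end{align}
models an interface over $\R^d$ driven by a space-time white noise $\dot{\mathcal W}$. Formally, $u=e^h$ solves the stochastic heat equation
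\begin{align}
\partial_t u=\tfrac12\Delta u+\beta u\dot{\mathcal W}.\tag{SHE}\label{eq:SHE}
\end{align}
Since the interface drifts, stationary states are sought for $h$ modulo additive constants, that is, for $u$ modulo multiplicative constants. The \emph{one force--one solution principle} asserts that all solutions with a given slope, started in the distant past, converge to a single stationary solution determined by the noise.

For $d=1$, Brownian motion is invariant \cite{BG97}, and the principle was proved in \cite{JRS22}. For the Burgers equation with other forcings, see \cite{EKMS00} on the circle and \cite{BCK14,BL19,DGR21} on the line. For $d\ge3$ and a weak regularized noise, stationary solutions can be built from the polymer martingale \cite{Kif97,HKN26}. Bakhtin and Khanin \cite{BK18} conjectured the principle for smooth noise in every dimension. The plane is covered by neither group of methods: paths are not ordered as they are on the line, and there is no weak disorder phase.

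In $d=2$, equation \eqref{eq:SHE} is given a meaning by the \emph{critical $2d$ stochastic heat flow} (SHF). This is a family $\sZ_{s,t}=\sZ^\vartheta_{s,t}(\dd x,\dd y)$, $s<t$, of random measures on $\R^2\times\R^2$, depending on a parameter $\vartheta\in\R$. It was constructed from directed polymers in \cite{CSZ23} and from the mollified equation in \cite{Tsa24}. We normalize it by
\[
E[\sZ_{s,t}(\dd x,\dd y)]=p_{t-s}(x-y)\,\dd x\,\dd y,\qquad p_t(x)=\frac1{2\pi t}e^{-|x|^2/2t}.
\]
Its marginals are singular \cite{CSZ25} and strictly positive on open sets \cite{CT25,Nak25}, and their masses have all negative moments \cite{LX26}. A renormalized logarithm, the critical $2d$ KPZ process, was constructed in \cite{BCC26}. As $t\to\infty$, the mass of a bounded set tends to zero \cite{CSZ25}, and it does so exponentially fast \cite{BCT25}. These results leave open what the flow looks like as it dies out. To our knowledge, neither the existence of a stationary state nor even the tightness of the ratio of the masses of two balls was known.

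To state our results, put $\ell(a)=1+\log^+(1/|a|)$. For a measure $\mu$ on $\R^2$, define the local energies
\[
\cE_x(\mu)=\iint_{B_2(x)\times B_2(x)}\ell(y-y')\,\mu(\dd y)\mu(\dd y'),\qquad x\in\Z^2 .
\]
We call $\mu$ \emph{regular} if they are all finite. The solution $\mu\sZ_{s,t}(\dd y)$ started from a regular measure is defined in Section \ref{sec:prel}. Our state space is
\[
\cS=\bigl\{\mu\neq0\text{ regular}:\ \log(1+\cE_x(\mu))=o(|x|)\text{ as }|x|\to\infty\bigr\}.
\]
It is preserved by the flow, and it contains every nonzero density of subexponential growth, in particular flat and bounded compactly supported data. We write $[\mu]=\mu/\mu(p_1)$.

\begin{thm}[One force--one solution]\label{thm:main}
Fix $\vartheta\in\R$. There are $\cS$-valued random measures $(\sU_t)_{t\in\R}$ such that, for every $u\in\cS$ and $t\in\R$,
\[
[u\sZ_{-T,t}]\longrightarrow\sU_t\qquad\text{vaguely in probability as }T\to\infty .
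\]
Moreover, $\sU_t=[\sU_s\sZ_{s,t}]$ almost surely for each $s<t$.
\end{thm}

This determines the ergodic behavior of the normalized flow.

\begin{thm}[Unique invariant law]\label{thm:inv}
The Markov process $[u\sZ_{0,t}]$ on $\{\mu\in\cS:\mu(p_1)=1\}$ has exactly one invariant probability measure, namely the law of $\sU_0$. For all $u,u'\in\cS$, the pair $([u\sZ_{0,t}],[u'\sZ_{0,t}])$ converges in law to $(\sU_0,\sU_0)$ as $t\to\infty$.
\end{thm}

No translation invariance or moment condition is imposed on the invariant law.

\begin{rem}
Other slopes are obtained from the shear invariance \eqref{eq:shear}. For $v\in\R^2$, the normalized flow started from $e^{v\cdot x}\dd x$ converges in probability, and its limit at time $0$ has the law of $[e^{v\cdot x}\sU_0(\dd x)]$. These laws are distinct: by translation and reflection invariance, the logarithm of the mass of $p_1(\cdot-x)$ is symmetric about $v\cdot x$. Hence exponential growth cannot be allowed in the definition of $\cS$.
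\end{rem}

Our argument gives convergence in probability only. We expect the following to hold as well.

\begin{conjecture}
The convergence in Theorem \ref{thm:main} holds almost surely.
\end{conjecture}

\section{Preliminaries}\label{sec:prel}

Let $P_t$ be the heat semigroup, and put $p_t^x=p_t(\cdot-x)$, $q_t^x=2\pi t\,p_t^x$ and $q_t=q_t^0$. Functions are identified with densities. Let $\cF_{s,t}$ be the $\sigma$-field generated by the flow inside $[s,t]$. The constants $c,C>0$ may depend on $\vartheta$ and change from line to line.

\subsection{The flow}

We use the following known facts.

\begin{prop}\label{prop:known}
\begin{enumerate}
\item[(i)] \cite{CSZ23,Tsa24} The SHF is the limit in finite-dimensional distributions of the rescaled partition functions of the nearest-neighbor directed polymer in an i.i.d.\ Gaussian environment. It is also the limit of the mollified equation \eqref{eq:SHE}. Consequently it is independent over disjoint time intervals, and its law is invariant under space-time translations, reflections, time reversal, and the shears
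\begin{align}\label{eq:shear}
\sZ_{s,t}(\dd x,\dd y)\mapsto e^{v\cdot(y-x)+|v|^2(t-s)/2}\,\sZ_{s,t}(\dd x+sv,\dd y+tv),\qquad v\in\R^2 .
\end{align}
\item[(ii)] \cite{CM24,Tsa24} For $r<s<t$, the composition of $\sZ_{r,s}$ and $\sZ_{s,t}$ through a mollifier converges in probability to $\sZ_{r,t}$ as the mollifier shrinks.
\item[(iii)] \cite{BC98,CSZ19,GQT21} Masses of bounded sets have all moments, and
\[
E[\sZ_{0,t}(\dd x,\dd y)\sZ_{0,t}(\dd x',\dd y')]=p_t(x-y)p_t(x'-y')\bigl(1+\mathsf k_t(x-x',y-y')\bigr)\dd x\dd y\dd x'\dd y',
\]
where
\[
\mathsf k_t(a,b)=\frac{4\pi}{p_{2t}(a-b)}\iint_{0<r<s<t}p_{2r}(a)G_\vartheta(s-r)p_{2(t-s)}(b)\,\dd r\dd s .
\]
The function $G_\vartheta$ is positive and continuous on $(0,\infty)$, and $\int_0^tG_\vartheta\le Ce^{Ct}$.
\item[(iv)] \cite[Theorem 1.1]{BCT25} $E[\sZ_{0,t}([0,1]^2\times\R^2)^{1/2}]\le Ce^{-ct}$.
\end{enumerate}
\end{prop}

For $t$ in a compact subset of $(0,\infty)$ we have
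\begin{align}\label{eq:kernel}
1+\mathsf k_t(a,b)\le C\ell(a)\ell(b).
\end{align}
Indeed, integrating at fixed $\tau=t-(s-r)$ gives
\[
\mathsf k_t(a,b)=2t\,e^{|a-b|^2/4t}\int_0^t\frac{G_\vartheta(t-\tau)}{\tau}e^{-(|a|^2+|b|^2)/4\tau}\,\mathrm K_0\Bigl(\frac{|a||b|}{2\tau}\Bigr)\dd\tau,
\]
where the Bessel function satisfies $\mathrm K_0(z)\le Ce^{-z}\ell(z)$. This is at most $C(\ell(a)+\ell(b))$ times
\[
\int_0^t\tau^{-1}G_\vartheta(t-\tau)e^{-(|a|+|b|)^2(1/\tau-1/t)/4}\dd\tau\le C\min(\ell(a),\ell(b)).
\]

Let $\mu,\nu$ be regular with compact support. By \eqref{eq:kernel}, the bound $P_\delta\ell\le C\ell$ and dominated convergence, $\sZ_{s,t}(P_\delta\mu,P_{\delta'}\nu)$ converges in $L^2$ as $\delta,\delta'\to0$. We denote the limit by $\sZ_{s,t}(\mu,\nu)$ and extend it to all regular measures by countable additivity. Freezing one argument defines the regular random measures $\mu\sZ_{s,t}$ and $\sZ_{s,t}\nu$. The formulas for the first two moments remain valid. By the same $L^2$ approximation, (ii) becomes
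\[
\sZ_{r,t}(\mu,\nu)=\sZ_{s,s'}(\mu\sZ_{r,s},\sZ_{s',t}\nu),\qquad r\le s<s'\le t .
\]
If $u\in\cS$, then \eqref{eq:kernel} gives $E[\cE_x(u\sZ_{s,t})]\le e^{o(|x|)}$. By the Borel--Cantelli lemma and the positivity in Lemma \ref{lem:convex} below, $u\sZ_{s,t}\in\cS$ almost surely.

\subsection{Inequalities inherited from the polymer}

The convexity in the next lemma is due to Auffinger and Chen \cite{AC15} and Chen \cite{Che23}. Liu and Xie \cite{LX26} observed that it applies to the SHF.

\begin{lem}\label{lem:convex}
Let $X=\sZ_{s,t}(\mu,\nu)$ with $0<E[X^2]<\infty$. Then $X>0$ almost surely, and $m\mapsto m^{-1}\log E[X^m]$, with value $E[\log X]$ at $m=0$, is convex on $(-\infty,2]$. Any finite family of such variables is positively associated.
\end{lem}

\begin{proof}
By \cite[Theorem 1]{Che23}, $m^{-1}\log E[e^{mF}]$ is convex when $F$ is a convex function of a Gaussian vector. This applies to the logarithm of a polymer partition function. In particular it bounds the negative moments in terms of the first two moments, so the convexity passes to limits in law with bounded second moments. Association holds for the polymer by the Harris inequality, and it also passes to limits in law.
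\end{proof}

If $E[X]=1$, it follows that
\begin{align}\label{eq:neg}
E[X^{-1}]\le E[X^2],\qquad E[X^{-2}]\le E[X^2]^3,\qquad E[X^m]\ge E[X^2]^{-(1-m)}\quad(0<m\le1).
\end{align}
Also, if $Y=\log X-E[\log X]$ and $\chi=\log E[e^{mY}]$ with $0<m\le1$, then
\begin{align}\label{eq:subG}
\log E[e^{\eta mY}]\le\eta^2\chi\quad(0\le\eta\le1),\qquad E[Y^2]\le2\chi/m^2 .
\end{align}

The next lemma says that two disjoint paths do no better than two paths in independent environments. It combines the path switching of \cite{KM59} with the site-by-site duplication of \cite{BK85}.

\begin{lem}\label{lem:det}
Suppose that $F_{ij}=\sZ_{s,t}(\mu_i,\nu_j)$, $i,j\in\{1,2\}$, have finite means. For $0<m<1$,
\[
E\bigl[|F_{11}F_{22}-F_{12}F_{21}|^m\bigr]\le E[F_{11}^m]E[F_{22}^m]+E[F_{12}^m]E[F_{21}^m].
\]
\end{lem}

\begin{proof}
By Fatou's lemma and uniform integrability, it suffices to treat the polymer. Expand both products as sums over pairs of paths. Exchanging the two paths after their first meeting cancels the pairs that meet. Hence the absolute value of the determinant is at most $D+D'$, where $D$ and $D'$ are the parts of $F_{11}F_{22}$ and $F_{12}F_{21}$ that come from disjoint pairs.

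In $D$, replace the weight $w$ that the second path sees at a space-time site by an independent copy $w'$, one site at a time. No disjoint pair uses a site twice. So each replacement changes $a+bw+b'w$ into $a+bw+b'w'$, where $a,b,b'\ge0$ are independent of $(w,w')$. The new expression is a convex combination of $a+(b+b')w$ and $a+(b+b')w'$. By concavity, the $m$-th moment does not decrease. Once all sites are replaced, we drop the disjointness constraint and obtain $E[D^m]\le E[F_{11}^m]E[F_{22}^m]$. The same argument applies to $D'$.
\end{proof}

\subsection{Erasing the noise on a short interval}

Since the SHF is singular, two pieces of it cannot be joined at a point. We will join them across a short \emph{gap} on which the noise is erased. Let $r\le s$ be integers, $j\in\{1,2,3\}$ and $t\ge s+j$. With $\mu=f\sZ_{r,s}$ and $\nu=\sZ_{s+j,t}h$,
\begin{align}\label{eq:gap}
E[\sZ_{r,t}(f,h)\mid\cF_{r,s}\vee\cF_{s+j,t}]=\langle\mu,P_j\nu\rangle .
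\end{align}
Thus inserting a gap increases the expectation of a concave function. In the other direction we need to bound the \emph{gap error}
\[
\er=\log^+\frac{\langle\mu,P_j\nu\rangle}{\sZ_{r,t}(f,h)} .
\]
Let $\cC$ be the set of nonzero functions $P_1\mu'$, where $\mu'$ is a measure. Let $H(\cdot|\cdot)$ denote relative entropy.

\begin{lem}\label{lem:gap}
\begin{enumerate}
\item[(a)] Let $f,h\in\cC$ satisfy $\langle f,P_{t-r}h\rangle<\infty$. They may be random if they are independent of $\cF_{r,t}$. Then $E[e^\er]\le C$. If the density of $\tP$ depends only on the flow outside the gap, then $\tE[\er]\le C\log(2+H(\tP|P))$.
\item[(b)] Let $h=u\in\cS$, $r\ge0$ and $t=T\ge s+j+1$. Let $f=p_1^x$, or $f=q_a$ with $1\le a\le T$. Then $E[\er^2]\le C_{u,x}(1+2^{s-T}T)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a probability measure $\rho$ put
\[
I(\rho)=\iint\ell(y-y')\,\rho(\dd y)\rho(\dd y'),\qquad J(\rho)=\iint\bigl(1+|y-y'|^{-1}\bigr)\rho(\dd y)\rho(\dd y').
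\]
Jensen's inequality gives $I\le(\iint\ell^2\dd\rho\dd\rho)^{1/2}\le1+\log J$. We show that one unit of time turns a bound on $I$ into a bound on $J$.

Condition on $\nu$. For $r\le i\le s$ let $h_i=P_{s+j-i}\nu$, $\mu_i=f\sZ_{r,i}$ and $\rho_i=h_i\mu_i/\mu_i(h_i)$. Given $\mu_i$, the variable $X_i=\mu_{i+1}(h_{i+1})/\mu_i(h_i)$ has mean one. The probability density $y\mapsto p_1(x-y)h_{i+1}(y)/h_i(x)$ is a mixture of Gaussians of variance $1/2$, so it is bounded by a constant. Therefore \eqref{eq:kernel} gives
\[
E[X_i^2\mid\mu_i]\le E[X_i^2J(\rho_{i+1})\mid\mu_i]\le CI(\rho_i).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:neg},
\begin{align}\label{eq:contract}
E[J(\rho_{i+1})^{1/2}\mid\mu_i]\le CI(\rho_i)^2\le C(1+\log J(\rho_i))^2\le\tfrac12J(\rho_i)^{1/2}+C .
\end{align}
Since $f\in\cC$, the density of $\rho_r$ is also bounded by a constant. Hence, for an arbitrary measure $\nu$ with $0<\langle f,h_r\rangle<\infty$,
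\begin{align}\label{eq:reg}
E[J(\rho)^{1/2}]\le C,\qquad\text{where }\rho=\rho_s=\frac{(P_j\nu)\,\mu}{\langle\mu,P_j\nu\rangle}.
\end{align}

Let $\rho'=(P_j\mu)\nu/\langle\mu,P_j\nu\rangle$ and $\mathcal J=J(\rho)J(\rho')$. By \eqref{eq:kernel} and the Cauchy--Schwarz inequality, the conditional second moment of $\sZ_{s,s+j}(\mu,\nu)/\langle\mu,P_j\nu\rangle$ is at most $C(1+\log\mathcal J)^2$. So \eqref{eq:neg} gives
\begin{align}\label{eq:errJ}
E[e^\er\mid\mu,\nu]\le C(1+\log\mathcal J)^2 .
\end{align}
In case (a), \eqref{eq:reg} holds for $\rho'$ too, by time reversal. Hence $E[\mathcal J^{1/4}]\le C$, and the entropy inequality gives $\tE[\log\mathcal J]\le4H(\tP|P)+C$. This proves (a).

In case (b), the reversed recursion starts at time $T$ from $\rho_0'\propto(P_\tau\mu)u$, where $\tau=T-s\ge2$. We let its first step have length in $[1,2)$, so that $T$ need not be an integer. Since $\cE_z(u)\le Ce^{2|z|}$,
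\[
I(\rho_0')\le1+u(P_\tau\mu)^{-2}\sum_{z\in\Z^2}\cE_z(u)\sup_{B_2(z)}(P_\tau\mu)^2\le e^{CT}\,\frac{\mu(e^{|\cdot|})^2}{\mu(q_1)^2}.
\]
Both $\mu(e^{|\cdot|})$ and $\mu(q_1)^{-1}$ have mean at most $e^{CT}$, by \eqref{eq:neg} and Proposition \ref{prop:known}(iii). Thus $E[\log I(\rho_0')]\le CT$. By \eqref{eq:contract}, we have $E[\log J]\le CT$ after the first step, and each later step halves $E[\log J]$ up to an additive constant. Hence
\begin{align}\label{eq:regu}
E[\log J(\rho')]\le C(1+2^{s-T}T).
\end{align}
Finally, \eqref{eq:errJ} gives $E[\er^2\mid\mu,\nu]\le C(1+\log\mathcal J)$, and (b) follows.
\end{proof}

\subsection{Fractional moments}

Let $W_n(x,y)=\sZ_{0,n}(p_1^x,p_1^y)/p_{n+2}(x-y)$ and $W_n=W_n(0,0)$. By translation and shear invariance, $W_n(\cdot,\cdot)$ is a stationary field on $\R^4$. It has mean one, $E[W_n^2]\le e^{Cn}$, and
\begin{align}\label{eq:rep}
\sZ_{0,n}(P_1\mu,P_1\nu)=\iint p_{n+2}(x-y)W_n(x,y)\,\mu(\dd x)\nu(\dd y).
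\end{align}
Inserting a unit gap and applying Jensen's inequality twice in \eqref{eq:rep}, we find that
\[
E[\log W_{n+n'+1}]\ge E[\log W_n]+E[\log W_{n'}]-C .
\]
Hence $\lambda=\lim n^{-1}E[\log W_n]$ exists and $E[\log W_n]\le\lambda n+C$. By Proposition \ref{prop:known}(iv), $\lambda<0$. We set
\[
Z_{s,t}=e^{-\lambda(t-s)}\sZ_{s,t},\qquad L_n(x,y)=\log W_n(x,y)-\lambda n,\qquad L_n=L_n(0,0),\qquad g_n=\max_{1\le i\le n}E[L_i^-].
\]
The factor $e^{-\lambda j}$ that belongs to a gap will be absorbed in the constants. By \eqref{eq:neg}, $g_n\le Cn$. Jensen's inequality in \eqref{eq:rep} gives
\begin{align}\label{eq:jensen}
E\Bigl[\log^+\frac{\langle f,P_nh\rangle}{Z_{0,n}(f,h)}\Bigr]\le g_n,\qquad f,h\in\cC .
\end{align}
Let $1\le s\le n$, and suppose that the density of $\tP$ is $\cF_{s+1,s+1+n}$-measurable. Insert a unit gap on each side of this interval, and apply \eqref{eq:jensen} to the two outer intervals of length $s$. With Lemma \ref{lem:gap}(a), this gives
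\begin{align}\label{eq:conn}
\tE\bigl[(\log Z_{s+1,s+1+n}(q_s,q_s)-L_{n+2s+2})^+\bigr]\le2g_s+C\log\bigl(2n+H(\tP|P)\bigr).
\end{align}

\begin{lem}\label{lem:psi}
For $0<m\le1$, let $\Lambda_n(m)=\log E[e^{mL_n}]$. The limit $\psi(m)=\lim\Lambda_n(m)/n$ exists. The function $\psi$ is nonnegative, convex, and positive near $1$, and $\psi(m)/m^2$ is nondecreasing. For integers $1\le s\le n$,
\begin{gather}
\Lambda_n(m)\le n\psi(m)+Cm\log2n,\label{eq:Lam}\\
-\log(n/s)-C\le\log E[Z_{0,n}(q_s,q_s)^m]-n\psi(m)\le C\bigl(s\psi(m)+mg_s+m\log2n\bigr),\label{eq:mom}\\
g_n\le4g_s+\frac Cm\bigl(1+n\psi(m)+\log(n/s)\bigr)+C\log2n.\label{eq:chain}
\end{gather}
If $s\ge2$, then also
\begin{align}\label{eq:box}
\log E\Bigl[\sup_{|x|,|y|\le5\sqrt{s/m}}e^{mL_n(x,y)}\Bigr]\le n\psi(m)+C\bigl(1+s\psi(m)+mg_s+m\log2n\bigr).
\end{align}
\end{lem}

\begin{proof}
If $X=Z_{0,n}(f,h)$ with $f,h\in\cC$, then $E[X^2]\le e^{Cn}E[X]^2$ by \eqref{eq:rep}. By \eqref{eq:neg}, the law with density proportional to $X^m$ therefore has relative entropy at most $Cn$. We also use the variational bound $\log E[e^Y]\ge\tE[Y]-H(\tP|P)$.

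Tilt in this way two intervals of lengths $n,n'$ that are separated by a gap of length $2$, with $f=h=p_1$. We have
\begin{align}\label{eq:pin}
p_2(z-z')\ge c\,p_1^x(z)p_1^x(z')\qquad\text{for all }x,z,z'.
\end{align}
So Lemma \ref{lem:gap}(a) gives $\Lambda_{n+n'+2}(m)\ge\Lambda_n(m)+\Lambda_{n'}(m)-Cm\log(n+n')$. This near-superadditivity gives the existence of $\psi$, with $0\le\psi(m)\le-\lambda m$. Iterating it with $n=n'$ gives \eqref{eq:Lam}.

The function $\psi$ is convex by H\"older's inequality. By Lemma \ref{lem:convex}, $\psi(m)/m$ is convex on $[0,1]$ with value $0$ at $0$, so $\psi(m)/m^2$ is nondecreasing. By \eqref{eq:neg}, $\psi(m)\ge-\lambda m-C(1-m)$, which is positive near $1$.

Applying \eqref{eq:conn} to the tilt by $Z(q_s,q_s)^m$, we get
\begin{align}\label{eq:conn2}
\log E[Z_{0,n}(q_s,q_s)^m]\le\Lambda_{n+2s+2}(m)+2mg_s+Cm\log2n .
\end{align}
This gives the upper bound in \eqref{eq:mom}. Since $p_1^x\le e^{|x|^2/s}q_s$ for $s\ge2$, \eqref{eq:box} follows.

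For the lower bound in \eqref{eq:mom}, let $b$ range over $\sqrt{s/m}\,\Z^2$ and put $V_n=\sum_bZ_{0,n}(q_s,q_s^b)^m$. Choosing $b$ nearest to $(z+z')/2$ shows that $p_2(z-z')\le e^{1/2m}\sum_bq_s^b(z)q_s^b(z')$. If $a\in\{1,2\}$ and $am\le1$, then $(\sum_bz_b^m)^a$ is concave in $(z_b)\ge0$. Inserting a gap of length $2$ and using the subadditivity of $z^m$ and Minkowski's inequality, we obtain
\begin{align}\label{eq:V}
E[V_{n+2+n'}^a\mid\cF_{0,n}]\le CV_n^aE[V_{n'}^a].
\end{align}
With $a=1$ and $V_n\ge Z_{0,n}(p_1,p_1)^m$, Fekete's lemma gives $E[V_n]\ge ce^{n\psi(m)}$. By \eqref{eq:shear},
\begin{align}\label{eq:shearq}
Z_{0,n}(q_s,q_s^b)\overset d=e^{-|b|^2/2(n+2s)}Z_{0,n}(q_s,q_s).
\end{align}
Thus $E[V_n]\le C(n/s)E[Z_{0,n}(q_s,q_s)^m]$, which completes the proof of \eqref{eq:mom}.

For $n\ge10s$, \eqref{eq:mom} and \eqref{eq:conn2} give $\Lambda_n(m/2)\ge-\log(n/s)-C-mg_s-Cm\log2n$. Lemma \ref{lem:convex} gives $mE[L_n]\ge4\Lambda_n(m/2)-\Lambda_n(m)$, and Jensen's inequality gives $mE[L_n^+]\le\log(1+e^{\Lambda_n(m)})$. So $E[L_n^-]$ is bounded by the right-hand side of \eqref{eq:chain}. To take the maximum over $10\le i\le n$, apply this bound to $i$ and $\min(s,\lfloor i/10\rfloor)$.
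\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Idea of the proof}

We reverse time, so that the data are placed in the distant future. We must show that the matrix $F_{ij}=Z_{0,T_j}(f_i,u_j)$ is almost of rank one.

Tilt the flow on an interval of length $N$ by the $2m$-th power of a partition function. The normalizing constant is about $e^{N\psi(2m)}\ge e^{4N\psi(m)}$. This is the gain of two polymers that share one favorable route. By Lemma \ref{lem:det}, the $m$-th moment of the determinant is only about $e^{2N\psi(m)}$. Hence the determinant is negligible under the tilted law. If this works at infinitely many scales, with densities bounded in $L^2$, then the average of many independent densities is close to $1$. The conclusion then holds under $P$.

The argument requires that entering and leaving the route cost only $O(1/m)$. The main work is to find such scales. We do this by showing that $\psi(m)$ cannot decay faster than every power of $m$.

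\subsection{Proof of Theorem \ref{thm:main}}

Fix $m_0\in(0,1)$ at which $\psi$ is positive and differentiable, and put
\[
m_k=8^{-k}m_0,\qquad n_k=\lfloor2\psi(m_0)/\psi(m_k)\rfloor\in\mathbb N\cup\{\infty\}.
\]
Then $n_k\ge64n_{k-1}$. When $n_k<\infty$, we have $c\le n_k\psi(m_k)\le C$, and for $k\ge1$ we put
\[
K_k=1+\log(n_k/n_{k-1})+m_k(g_{n_k}+\log n_k).
\]
The following lemma is proved in Section \ref{sec:key}.

\begin{lem}\label{lem:key}
All the $n_k$ are finite, and $\liminf_{k\to\infty}K_k<\infty$.
\end{lem}

Call $k$ \emph{good} if $K_k\le1+\liminf_jK_j$. For a good $k$ we write $m=m_k$, $n=n_k$ and
\[
\sigma(N)=m^{-1}\max(1,N/n)^{2/3}.
\]
In this subsection the constants do not depend on the good index. For $N\ge n$, apply \eqref{eq:chain} with the exponent $m\sqrt{n/N}$ and $s=n$, and use the monotonicity of $\psi(m)/m^2$. We find that, for all $N\ge1$,
\begin{align}\label{eq:sigma}
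g_N+\log2N\le C\sigma(N),\qquad N\psi(1/\sigma(N))\le C .
\end{align}

We first show that a solution coming from the distant future is nearly flat. This plays the role of the straightness estimates for geodesics in \cite{New95}.

\begin{prop}\label{prop:flat}
Let $u\in\cS$ and $\nu_t=Z_{t,T}u$. For fixed integers $t\ge0$ and $s\ge n$,
\[
\limsup_{T\to\infty}E\Bigl[\log\frac{\nu_t(q_s)}{\nu_t(q_n)}\Bigr]\le C\sigma(s).
\]
\end{prop}

\begin{proof}
Put $\Phi(t,a)=E[\log\nu_t(q_a)]$. Let $s\ge n$ and $t+s\le3T/4$, and insert the gap $[t+s-1,t+s]$. Since $P_sq_s=q_{2s}/2$, Lemma \ref{lem:gap}(b) and \eqref{eq:jensen} give
\begin{align}\label{eq:low}
\Phi(t,s)\ge\Phi(t+s,2s)-C\sigma(s).
\end{align}
For $s\le a\le2s$ and $0<\e\le1/2$, let
\[
\Xi=\sup_{x,y}\Bigl\{L_{s-1}(x,y)-\e\frac{|x|^2}{2(a-1)}-\e\frac{|x-y|^2}{2(s+1)}\Bigr\}.
\]
Cover $\R^4$ by cubes of side $\sqrt{s\sigma(s)}$. By \eqref{eq:box}, \eqref{eq:sigma} and stationarity, $E[e^{\Xi/\sigma(s)}]\le C\e^{-2}$. Since $q_a=2\pi aP_1p_{a-1}$, formulas \eqref{eq:gap} and \eqref{eq:rep} give
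\begin{align}\label{eq:up}
\Phi(t,a)\le\Phi\Bigl(t+s,\frac{a+s}{1-\e}\Bigr)+C\sigma(s)\log\frac1\e .
\end{align}

We also have
\begin{align}\label{eq:oT}
\Phi(t,a)=o(T)\qquad\text{uniformly in }t\le3T/4\text{ and }T/4\le a\le T.
\end{align}
For the upper bound, repeat the proof of \eqref{eq:up} with $\e=1/2$, erasing the noise on $[\lfloor T\rfloor-1,T]$. This gives $\Phi(t,a)\le\log u(q_{CT})+C\sigma(T)\le o(T)$, because $u\in\cS$. For the lower bound, insert a unit gap that ends at $\lfloor T\rfloor-1$. As in \eqref{eq:low}, we get $\Phi(t,a)\ge\Phi(\lfloor T\rfloor-1,1)-C\sigma(T)-C\sqrt T$. The first term is bounded below by \eqref{eq:neg}.

Now fix $t$ and $s\ge n$, and put $s_j=2^js$, $t_j=t+s_j-s$ and
\[
D_j(\delta)=\Phi\bigl(t_j,s_j/(1-\delta)\bigr)-\Phi(t_j,s_j).
\]
The function $D_j$ is convex and increasing, and $D_j(0)=0$. By \eqref{eq:low} and \eqref{eq:up} with $\e=\delta^2$, for $\delta\le1/100$,
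\[
D_j(\delta)\le D_{j+1}\bigl(\tfrac\delta2(1+3\delta)\bigr)+C\sigma(s_j)\log(1/\delta).
\]
Take $\delta_j=(j+10)^{-2}$ and $R_j=D_j(\delta_j)/(2^j\delta_j)$. Convexity gives
\[
R_j\le(1+3\delta_j)R_{j+1}+C\sigma(s)2^{-j/3}(j+10)^3 .
\]
Iterate up to the first $j$ with $s_j\ge T/4$. For that $j$, \eqref{eq:oT} gives $R_j\le2^{1-j}D_j(1/2)=o(1)$. Hence $\limsup_TD_0(1/100)\le C\sigma(s)$. Summing this estimate along a geometric sequence of integer variances between $n$ and $s$ proves the proposition.
\end{proof}

\begin{prop}\label{prop:rank}
Let $u_1,u_2\in\cS$, $x_1,x_2\in\R^2$ and $F_{ij}=Z_{0,T_j}(p_1^{x_i},u_j)$. Then $F_{11}F_{22}/(F_{12}F_{21})\to1$ in probability as $T_1,T_2\to\infty$.
\end{prop}

\begin{proof}
Fix $\e\in(0,1)$ and a large integer $D$. Let $k$ be good and large in terms of $D$, and then let $T_1,T_2$ be large. Put
\begin{gather*}
t=(D+4)n+3,\qquad\Psi=Dn\psi(m)\ge cD,\qquad X=Z_{2n+1,(D+2)n+1}(q_n,q_n),\\
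\nu^j=Z_{t,T_j}u_j,\qquad c_j=\nu^j(q_n),\qquad\mathcal B=\{|\det F|>\e F_{12}F_{21}\}.
\end{gather*}
Let $\tP_k$ have density $X^{2m}/E[X^{2m}]$. By \eqref{eq:mom} and $\psi(2m)\ge4\psi(m)$,
\begin{align}\label{eq:4Psi}
E[X^{2m}]\ge cD^{-1}e^{4\Psi}.
\end{align}
Since $k$ is good, $n\psi(4m)\le n_k\psi(m_{k-1})\le C$. So \eqref{eq:mom} also shows that the density of $\tP_k$ has second moment at most a constant $C_D$.

For a lower bound on $F_{ij}$, insert first the gap $[t-1,t]$, and then a unit gap on each side of the interval of $X$. By Lemma \ref{lem:gap}, and the Cauchy--Schwarz inequality for the first gap, the three errors have $\tP_k$-mean at most $C_D\le1/m$. The two remaining intervals have length $2n$ and are not tilted, so \eqref{eq:jensen} applies to them. Moreover,
\[
P_{2n+1}p_1^{x_i}\ge\frac cn\,q_n,\qquad P_{2n+2}\nu^j\ge\frac cn\,c_jq_n .
\]
Therefore $\tE_k[\log^+(c_jX/F_{ij})]\le C/m$. The law of $(\nu^1,\nu^2)$ is not affected by the tilt. By Markov's inequality and Proposition \ref{prop:flat}, each of the events
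\[
\mathcal G_1=\bigl\{F_{12}F_{21}\ge c_1c_2X^2e^{-D^{3/4}/m}\bigr\},\qquad\mathcal G_2=\bigl\{\nu^j(q_{4t+4})\le c_je^{D^{3/4}/m},\ j=1,2\bigr\}
\]
has $\tP_k$-probability at least $1-CD^{-1/12}$.

For an upper bound, note that \eqref{eq:rep} gives
\[
Z_{0,t-1}(p_1^{x_i},P_1\nu^j)\le C\nu^j(q_{4t+4})\sup_y\exp\Bigl(L_{t-1}(x_i,y)-\frac{|x_i-y|^2}{4(t+1)}\Bigr).
\]
Cover the plane by squares of side $\sqrt{n/m}$, and use \eqref{eq:gap} and \eqref{eq:box} with $s=n$. We get
\[
E[F_{ij}^m\mid\nu^1,\nu^2]\le D^Ce^{\Psi}\nu^j(q_{4t+4})^m .
\]
Now apply Lemma \ref{lem:det} conditionally on $(\nu^1,\nu^2)$. With \eqref{eq:4Psi}, this gives
\[
\tP_k(\mathcal B\cap\mathcal G_1\cap\mathcal G_2)\le\frac{e^{D^{3/4}}}{\e E[X^{2m}]}E\Bigl[\Bigl|\frac{\det F}{c_1c_2}\Bigr|^m;\mathcal G_2\Bigr]\le\e^{-1}D^Ce^{3D^{3/4}-2\Psi}.
\]
Thus, if $D$ is large, $\limsup_{T_1,T_2}\tP_k(\mathcal B)\le CD^{-1/12}$ for all large good $k$.

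By Lemma \ref{lem:key}, for any $r$ we can choose $r$ such indices whose tilted intervals are disjoint. The corresponding densities are independent, so their average has mean one and variance at most $C_D/r$. Hence
\[
\limsup_{T_1,T_2\to\infty}P(\mathcal B)\le CD^{-1/12}+\sqrt{C_D/r}.
\]
Let $r\to\infty$ and then $D\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a good $k$, and let $\hat\nu_T=Z_{0,T}u/Z_{0,T}(q_n,u)$. For integers $s\ge n$ put
\[
Q_s(\nu)=\iint(1+|y-y'|^{-1})q_s(y)q_s(y')\,\nu(\dd y)\nu(\dd y')=\nu(q_s)^2J\bigl(q_s\nu/\nu(q_s)\bigr).
\]
Then $Q_s(\hat\nu_T)\ge1$. Apply Proposition \ref{prop:flat}, and apply \eqref{eq:regu} with $\mu=q_{s-1}$ and $j=1$. We obtain
\begin{align}\label{eq:Q}
\limsup_{T\to\infty}E[\log Q_s(\hat\nu_T)]\le Cs^{2/3}.
\end{align}
A set of the form $\{\nu:Q_s(\nu)\le M_s\text{ for all }s\}$ is vaguely compact. On such a set, the maps $\nu\mapsto\nu(q_s^x)$ are continuous. For $f\in C_c(\R^2)$, so is the map $\nu\mapsto Z_{-r,0}(f,\nu)\in L^2$. Indeed, its covariance kernel is continuous off the diagonal, has Gaussian decay, and has only a logarithmic singularity by \eqref{eq:kernel}.

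Along any sequence $T\to\infty$, \eqref{eq:Q} shows that $\hat\nu_T$ lies in one such set with probability uniformly close to one. Take two choices of $u$ and of the sequence, and let $(\nu,\nu')$ be a joint limit in law. Then $\nu(q_n)=\nu'(q_n)=1$. By Proposition \ref{prop:rank}, the functions $P_1\nu$ and $P_1\nu'$ are proportional. Hence $\nu=\nu'$. It follows that $\hat\nu_T$ converges in probability to a measure $U_0$ that does not depend on $u$, and that $[\hat\nu_T]\to[U_0]$.

By \eqref{eq:Q}, Fatou's lemma and the Borel--Cantelli lemma, $\log Q_s(U_0)\le s^{3/4}$ for all large dyadic $s$. Taking $s\asymp|x|^{8/7}$ gives $\cE_x(U_0)\le\exp(C|x|^{6/7})$ for large $x$. So $U_0\in\cS$.

Time translation defines $U_t$ for every $t$. By the $L^2$ continuity above and independence, $Z_{-r,0}\hat\nu_T\to Z_{-r,0}U_0$ in probability for each $r>0$. The left-hand side is proportional to $Z_{-r,T}u$, so the limit is proportional to $U_{-r}$. Reversing time gives the theorem.
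\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
The pair in the statement has the law of $([u\sZ_{-t,0}],[u'\sZ_{-t,0}])$, which converges to $(\sU_0,\sU_0)$. The law of $\sU_t$ does not depend on $t$, and $\sU_0$ is independent of $\cF_{0,t}$. Hence this law is invariant. Integrating the convergence against any other invariant law shows that the two coincide.
\end{proof}

\subsection{Proof of Lemma \ref{lem:key}}\label{sec:key}

By \eqref{eq:chain}, $m_kg_{n_k}\le\frac12m_{k-1}g_{n_{k-1}}+C(1+\log(n_k/n_{k-1})+m_k\log n_k)$. Hence, whenever $n_j<\infty$,
\begin{align}\label{eq:sumK}
\sum_{k=1}^jK_k\le C\log n_j .
\end{align}

We first estimate the gain that can be found by searching through consecutive time intervals. Let $L_n^{(i)}$ be independent copies of $L_n$, and put
\[
\cM(N)=0\vee\max\Bigl\{E\bigl[\max_{i\le R}L_n^{(i)}\bigr]-\log n:\ R,n\ge1,\ R(n+4)\le N\Bigr\}.
\]
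The stopping argument in the next proof is adapted from Junk's work on the weak disorder phase \cite{Jun22}.

\begin{lem}\label{lem:island}
As $N\to\infty$, $\cM(N)\ge(m_0^{-1}-o(1))\log N$. Moreover, for $k\ge1$ and $n_k\le N<\infty$,
\[
m_k\cM(N)\ge\tfrac1{15}\log(N/n_k)-CK_k .
\]
\end{lem}

\begin{proof}
If $P(L_n\ge z)\ge p$ with $z>0$, then
\begin{align}\label{eq:max}
E\bigl[\max_{i\le R}L_n^{(i)}\bigr]\ge z-(z+g_n)(1-p)^{R-1}.
\end{align}
Put $\gamma=\psi'(m_0)>0$. Under the tilt by $e^{m_0L_n}$, the variable $L_n/n$ converges to $\gamma$ in probability. Hence
\[
P\bigl(L_n\ge(\gamma-o(1))n\bigr)\ge e^{-n(m_0\gamma-\psi(m_0))-o(n)} .
\]
Taking $n=\lfloor\log N/(m_0\gamma)\rfloor$ and $R=\lfloor N/(n+4)\rfloor$ proves the first assertion.

For the second, let $m=m_k$, $s=n_{k-1}$ and $y=\frac15\log(N/n_k)$. We may assume that $y\ge C_0K_k$ for a large constant $C_0$. With $V$ as in \eqref{eq:V}, put $t_j=j(s+2)-2$, $v_j=V_{t_j}$ and $v_0=1$. Since $E[V_n]\ge ce^{n\psi(m)}$, there is $j_0\le Cyn_k/s$ with $M:=\max_{j\le j_0}E[v_j]\ge2e^y$. Note that $\log j_0\le K_k+\log y+C$.

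Let $\tau$ be the first $j$ with $v_j>e^y$. Using \eqref{eq:V} with $a=1$ and with $a=2$, we get
\[
M\le e^y+CM\,E[v_\tau;\tau\le j_0],\qquad E[v_\tau^2;\tau\le j_0]\le Cj_0e^{2y}E[v_1^2].
\]
The first inequality gives $E[v_\tau;\tau\le j_0]\ge c$. Also $E[v_1^2]\le e^{CK_k}$, by \eqref{eq:shearq}, \eqref{eq:mom} and $s\psi(2m)\le C$. The Cauchy--Schwarz inequality now shows that, for some $j\le j_0$,
\[
P(v_j>e^y)\ge j_0^{-2}e^{-2y-CK_k}\ge e^{-5y/2}.
\]

Let $X=Z_{0,t_j}(q_s,q_s)^m$, so that $E[X]\le e^{Cy}$ by \eqref{eq:mom}. By \eqref{eq:shearq}, the term of $v_j$ with $b=\sqrt{s/m}\,z$ is stochastically smaller than $e^{-|z|^2/8j_0}X$. The terms with $|z|>j_0y$ have total mean at most $e^{-3y}$, and there are at most $e^{y/8}$ other terms. A union bound gives $P(X>e^{3y/4})\ge e^{-11y/4}$.

Apply \eqref{eq:conn} to the law conditioned on a time shift of this event. For $n=t_j+2s+2\le Cyn_k$, Markov's inequality gives
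\[
P(L_n\ge y/2m)\ge e^{-3y}.
\]
By \eqref{eq:chain}, $mg_n\le Cy$. Taking $R=\lceil e^{4y}\rceil$ in \eqref{eq:max}, we have $R(n+4)\le N$ and obtain $m\cM(N)\ge y/3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Suppose that the lemma fails. We will show that the free energy over a time $T$ then has variance $T^{o(1)}$, and that the polymer at a given time is spread over at most $T^{1+o(1)}$ sites. The martingale lower bound on the variance, in the manner of \cite{NP95}, is borderline for this number of sites. We obtain a contradiction by showing that the past of the flow reduces the number to $T^{1-c}$.

\medskip\noindent\emph{Step 1: Setting.}
Let $\mathsf f(n)=E[\log Z_{0,n}(p_1,p_1)]$. Since $E[L_n]\le C$, we have $\mathsf f(n)\to-\infty$. We let $T\to\infty$ along integers such that
\begin{align}\label{eq:record}
\mathsf f(n)\le\mathsf f(T)\qquad\text{for all }n\ge T .
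\end{align}
Put $T_*=\lfloor T/\log T\rfloor$ and $\kappa=\min\{k:n_k\ge T_*\}$. Since the lemma fails, either $\kappa$ is bounded or $K_k\to\infty$. In both cases $\kappa=o(\log T)$, by \eqref{eq:sumK}. Hence $m_\kappa=T^{-o(1)}$, while $T\psi(m_\kappa)\le C\log T$. For $1\le k\le\kappa$ put
\[
N_k=\min(n_k,T_*),\qquad K_k'=1+m_k(g_{N_k}+\log T).
\]
As in \eqref{eq:sumK}, $\sum_{k\le\kappa}K_k'\le C\log T$. Consequently $\sum_{k\le\kappa}\sqrt{K_k'}=o(\log T)$.

Let $F=\log Z_{0,T}(p_1,p_1)$. Using \eqref{eq:chain} with $s=1$, \eqref{eq:Lam} and \eqref{eq:subG}, all with $m=m_\kappa$, we obtain
\begin{align}\label{eq:var}
g_T\le T^{o(1)},\qquad\Var(F)\le T^{o(1)}.
\end{align}

Let $\Av$ denote the average over the integers $t\in[T/3,\,2T/3-2]$. For such a $t$, and $x\in\Z^2$, put
\[
\mu=p_1Z_{0,t},\quad\nu=Z_{t+2,T}\,p_1,\quad A(x)=\log\mu(p_1^x),\quad B(x)=\log\nu(p_1^x),\quad w_x=\frac{e^{A(x)+B(x)}}{\sum_ze^{A(z)+B(z)}} .
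\]
Given the flow, sample $S\in\Z^2$ from $w$. The denominator of $w$ is comparable to $\langle\mu,P_2\nu\rangle$, so by \eqref{eq:gap} its logarithm has mean at least $\mathsf f(T)-C$. By \eqref{eq:Lam}, for $m=m_\kappa$,
\[
E[e^{m(A(x)+B(x))}]\le T^Ce^{-2m|x|^2/(T+2)} .
\]
Hence $E[|S|^2]/T\le E[\log\sum_xw_xe^{|x|^2/T}]\le T^{o(1)}$. The Shannon entropy of $S$ therefore satisfies
\begin{align}\label{eq:HS}
H(S)\le\log(1+E[|S|^2])+C\le(1+o(1))\log T .
\end{align}
Since $E[-\log w_S]\le H(S)$, we also get
\begin{align}\label{eq:AB}
E[A(S)+B(S)]\ge\mathsf f(T)-(1+o(1))\log T .
\end{align}
We will use the following consequence of Jensen's inequality applied to $\sum_x(1+|x|)^{-3}e^{c\zeta(x)}$. For any random point $X\in\Z^2$,
\begin{align}\label{eq:random}
\sup_xE[e^{c\zeta(x)}]\le C\ \text{ and }\ E[|X|^2]\le T^C\quad\Longrightarrow\quad E[\zeta(X)]\le C\log T .
\end{align}

\medskip\noindent\emph{Step 2: Conditional concentration.}
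Let
\[
A_k(x)=E[A(x)\mid\cF_{0,t-N_k-1}],\qquad\chi_k^A(x)=\log E\bigl[e^{m_k(A(x)-A_k(x))}\mid\cF_{0,t-N_k-1}\bigr].
\]
Define $B_k$ and $\chi_k^B$ symmetrically, with $\cF_{t+N_k+3,T}$. Let $M_k=\max_x(A_k+B_k)(x)$. We have
\[
E\Bigl[\sum_xe^{(A_k+B_k)(x)+|x|^2/T}\Bigr]\le e^{CT},\qquad E[(A_k+B_k)(0)]\ge-CT .
\]
So the maximum is attained, at a point with second moment at most $CT^2$. We claim that, for every random point $X$ as in \eqref{eq:random},
\begin{align}\label{eq:conc}
E[(\chi_k^A+\chi_k^B)(X)]\le4m_kE[M_k-(A_k+B_k)(X)]+CK_k' .
\end{align}

To prove this, write $m=m_k$ and $N=N_k$, and put
\[
\mu'=p_1Z_{0,t-N-1},\qquad a(x)=\log P_{N+2}\mu'(x),\qquad\pi_x(\dd z)=e^{-a(x)}p_{N+2}(z-x)\mu'(\dd z).
\]
Inserting the gap $[t-N-1,t-N]$ replaces $e^{A(x)}$ by a constant multiple of $e^{a(x)}\int e^{L_N(z,x)}\pi_x(\dd z)$, with $L_N$ independent of $\mu'$. Hence
\begin{align}\label{eq:Alow}
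A_k(x)\ge a(x)-g_N-C-\zeta(x),
\end{align}
where $\zeta(x)$ is the conditional mean of the gap error. By Lemma \ref{lem:gap}(a), $E[e^{\zeta(x)}]\le C$.

Let $r=\lceil\sqrt{(N+2)/m}\rceil$, and let $\Delta h(x)=\sum_{i,\pm}h(x\pm re_i)-4h(x)$. Then
\[
\delta:=\Delta a(x)+\frac{2r^2}{N+2}=\sum_{i=1,2}\log\Bigl(\pi_x\bigl(e^{rz_i/(N+2)}\bigr)\,\pi_x\bigl(e^{-rz_i/(N+2)}\bigr)\Bigr),
\]
and both terms of the sum are nonnegative. So there is a point $z^*$ with $\pi_x(e^{\pm r(z-z^*)_i/(N+2)})\le e^{\delta/2}$ for both $i$ and both signs. A square $\square$ of side $r$ at sup-distance $jr$ from $z^*$ then satisfies $\pi_x(\square)^m\le\min(1,e^{m\delta/2-j})$. Summing over a tiling by such squares gives $\sum_\square\pi_x(\square)^m\le C(1+m\delta)^2$. By \eqref{eq:gap} and \eqref{eq:box} with $s=N$,
\begin{align}\label{eq:Aup}
mA_k(x)\le mA_k(x)+\chi_k^A(x)\le ma(x)+CK_k'+2\log(1+m\delta).
\end{align}
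Use \eqref{eq:Alow} at the four neighbors of $x$ and \eqref{eq:Aup} at $x$. This gives
\[
m\delta-8\log(1+m\delta)\le m\Delta A_k(x)+CK_k'+m\sum_{i,\pm}\zeta(x\pm re_i).
\]
The left-hand side is at least $2\log(1+m\delta)-C$. Using \eqref{eq:Alow} and \eqref{eq:Aup} at $x$ once more, we get
\[
\chi_k^A(x)\le m\Delta A_k(x)+CK_k'+m\zeta(x)+m\sum_{i,\pm}\zeta(x\pm re_i).
\]
Add the same bound for $B$. Since $\Delta(A_k+B_k)\le4(M_k-A_k-B_k)$, \eqref{eq:conc} follows from \eqref{eq:random}.

\medskip\noindent\emph{Step 3: Choosing a site without seeing the nearby noise is costly.}
Let $\Sigma_k=E[A(S)+B(S)]-E[M_k]$. We show that, uniformly in $1\le k\le\kappa$,
\begin{align}\label{eq:slack}
\Av\Sigma_k\ge(1-o(1))\cM(N_k)-(1+o(1))\log T-Cm_k^{-1}\sqrt{K_k'} .
\end{align}

Take $R,n$ with $R(n+4)\le N_k$, and admissible times $t_i=t_0+i(n+4)$, $0\le i<R$. We work on the longer interval $[0,T']$, where $T'=T+n+2$. For each $i$, build $A$ from $[0,t_i]$ and $B$ from $[t_i+n+4,T']$. This pair has the same law as the pair of Step 1 at $t=t_i$. Let $M^{(i)}$ be the corresponding value of $M_k$, let $x_i$ be a maximizer, and put $U_i=A(x_i)+B(x_i)-M^{(i)}$. By \eqref{eq:subG} and \eqref{eq:conc},
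\[
E[U_i^2]\le CK_k'/m_k^2 .
\]

All the $x_i$ and $M^{(i)}$ are determined by the flow outside $[t_0,t_0+R(n+4)]$. Let $\xi_i$ be the variable $L_n(x_i,x_i)$ computed on the interval $I_i=[t_i+2,t_i+n+2]$. Then the $\xi_i$ are independent copies of $L_n$, and they are independent of that outer flow. Let $\tau$ be the index of the largest one, with ties broken at random. Inserting a gap of length $2$ on each side of $I_i$ and using \eqref{eq:pin}, we get
\[
\log Z_{0,T'}(p_1,p_1)\ge M^{(i)}+U_i+\xi_i-\log n-C-\er_i,
\]
where $\er_i$ is a sum of two gap errors.

We take $i=\tau$. The index $\tau$ is uniform and independent of the $M^{(i)}$. Lemma \ref{lem:gap}(a), applied to $P(\,\cdot\mid\tau=i)$, gives $E[\er_\tau]\le C\log\log T$. The variable $U_i$ does not depend on the flow in $I_i$. Given the flow outside $I_i$, the conditional probability of $\{\tau=i\}$ has second moment at most $2/R^2$, as it does for the minimum of $R-1$ independent uniform variables. Hence $|E[U_\tau]|\le\sqrt2\max_i\|U_i\|_2$. With \eqref{eq:record}, we conclude that
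\[
\frac1R\sum_iE[M^{(i)}]\le\mathsf f(T)-\Bigl(E\bigl[\max_{i\le R}L_n^{(i)}\bigr]-\log n\Bigr)+Cm_k^{-1}\sqrt{K_k'}+C\log\log T .
\]
Since $N_k\le T_*=o(T)$, disjoint progressions of this kind cover all but a fraction $o(1)$ of the admissible times. For the remaining times, and for all times if $\cM(N_k)=0$, we use $R=n=1$. Together with \eqref{eq:AB}, this proves \eqref{eq:slack}.

We deduce that there are $k_1$ and $c_1>0$, independent of $T$, such that
\begin{align}\label{eq:total}
\sum_{k=k_1}^\kappa m_k\Av\Sigma_k\ge c_1\log T .
\end{align}
If $\kappa$ is bounded, it is eventually constant. We then take $k_1=\kappa$ and use the first part of Lemma \ref{lem:island}, recalling that $m_0<1$. If $\kappa\to\infty$, let $k_1>d$ be fixed integers. The second part of Lemma \ref{lem:island} and \eqref{eq:sumK} give
\begin{align*}
8^d\sum_{k=k_1}^\kappa m_k\cM(N_k)&\ge\sum_{k=k_1}^\kappa\Bigl(\frac1{15}\log\frac{N_k}{n_{k-d}}-CK_{k-d}\Bigr)\\
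&\ge\frac{\log T_*}{15}+\Bigl(\frac{d-1}{15}-C\Bigr)\log n_{\kappa-d}-O(1).
\end{align*}
Choose $d$ so that the last coefficient is positive. Then choose $k_1$ so that $\sum_{k\ge k_1}m_k\le8^{-d}/60$. Now \eqref{eq:slack} gives \eqref{eq:total}.

\medskip\noindent\emph{Step 4: The past carries information about $S$.}
Let $0<\eta\le1/8$ and $\theta_k=\sum_{j=k}^\kappa m_j\le\frac87m_k$. With the convention $A_{k_1-1}=A$, define
\[
\log\Pi^A=\sum_{k=k_1}^\kappa\bigl(\eta\theta_k(A_{k-1}-A_k)-2\eta^2\chi_k^A\bigr)=\sum_{k=k_1}^\kappa\bigl(\eta m_k(A-A_k)-2\eta^2\chi_k^A\bigr),
\]
and define $\Pi^B$ in the same way. By Jensen's inequality and \eqref{eq:subG}, the exponential of the $k$-th term of the first sum has mean at most one given $\cF_{0,t-N_k-1}$. Hence $E[\Pi^A(x)]\le1$ for every $x$. On the other hand, \eqref{eq:conc} gives
\[
E[\log(\Pi^A\Pi^B)(S)]\ge\sum_{k=k_1}^\kappa\Bigl(\eta m_k\Sigma_k+(\eta-8\eta^2)m_kE[M_k-(A_k+B_k)(S)]-C\eta^2K_k'\Bigr).
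\]
The middle terms are nonnegative. By \eqref{eq:total}, the average over $t$ is at least $(c_1\eta-C\eta^2)\log T$. Time reversal exchanges $A$ and $B$ and preserves $\Av$. So, for a small $\eta$ and some $c_0\in(0,1/3)$,
\[
\Av E[\log\Pi^A(S)]\ge3c_0\log T .
\]

Let $\alpha(x)=E[w_x\mid\cF_{0,t}]$ and $\bar\alpha(x)=E[w_x]$. Since $\Pi^A$ is $\cF_{0,t}$-measurable, $E[\Pi^A(S)\bar\alpha(S)/\alpha(S)]\le1$. Jensen's inequality and \eqref{eq:HS} give
\[
\Av E[-\log\alpha(S)]\le\Av\bigl(H(S)-E[\log\Pi^A(S)]\bigr)\le(1-2c_0)\log T .
\]
The set $\Gamma_t=\{x:\alpha(x)\ge T^{-1+c_0}\}$ is $\cF_{0,t}$-measurable. By Markov's inequality,
\begin{align}\label{eq:Gamma}
|\Gamma_t|\le T^{1-c_0},\qquad\Av P(S\in\Gamma_t)\ge c_0 .
\end{align}

\medskip\noindent\emph{Step 5: The variance is large.}
Let $\mu_x=e^{-A(x)}p_1^x\mu$ and $\nu_x=e^{-B(x)}p_1^x\nu$. These are probability measures. By \eqref{eq:reg} and \eqref{eq:random}, $E[I(\mu_S)+I(\nu_S)]\le C\log T$. Also
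\[
\sum_xw_x\,\mu_x\bigl(e^{|\cdot-x|^2/4}\bigr)\le C\frac{\langle\mu,P_3\nu\rangle}{\langle\mu,P_2\nu\rangle}.
\]
So Lemma \ref{lem:gap}(a) and \eqref{eq:record} give $\frac14E[\mu_S(|\cdot-S|^2)]\le\mathsf f(T+1)-\mathsf f(T)+C\le C$. The same bound holds for $\nu_S$. Call $x$ \emph{typical} if $I(\mu_x),I(\nu_x)\le\log^2T$ and both measures give mass at least $1/2$ to $B_{R_0}(x)$. For a large constant $R_0$, the point $S$ is typical with probability at least $1-c_0/2$.

Let $Y_x$ be the mass that $\sZ_{t,t+2}$ gives to $(x+[0,1)^2)\times(x+[0,1)^2)$. Condition on $(\mu,\nu)$. By association, $\Cov(F,Y_x)\ge0$. We claim that
\begin{align}\label{eq:cov}
\Cov(F,Y_x)\ge cw_x/\log^9T\qquad\text{if $x$ is typical}.
\end{align}

Put $X=\sZ_{t,t+2}(\mu,\nu)/\langle\mu,P_2\nu\rangle$ and $X'=\sZ_{t,t+2}(\mu_x,\nu_x)$. Then $F-\log X$ is constant. Since $p_1\le1$, we can write $X=\omega X'+X''$, where $\omega\ge cw_x$ and $X''$ is a sum of two variables as in Lemma \ref{lem:convex}. For $b>0$, the function $\log X-\omega X'/(b+X)$ is increasing in $(X',X'')$. By association,
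\[
\Cov(F,Y_x)\ge\frac\omega b\Cov\Bigl(X'-\frac{X'X}{b+X},\,Y_x\Bigr).
\]
The kernel $\mathsf k_2$ is bounded below on bounded sets, so $\Cov(X',Y_x)\ge c$. By H\"older's inequality, \eqref{eq:kernel} and $E[X]=1$, the covariance of $X'X/(b+X)$ with $Y_x$ is at most
\[
2\|X'\|_2\,\Bigl\|\frac X{b+X}\Bigr\|_4\|Y_x\|_4\le Cb^{-1/4}\log^2T .
\]
Taking $b=\log^9T$ proves \eqref{eq:cov}.

Finally, let $\widehat Y_t=\sum_{x\in\Gamma_t}(Y_x-E[Y_x])$. By Proposition \ref{prop:known}(iii), $\sum_z\Cov(Y_x,Y_z)\le C$, with nonnegative terms. So $E[\widehat Y_t^2]\le CT^{1-c_0}$. For times $t$ of the same parity, the $\widehat Y_t$ are martingale differences. Summing over the admissible times and using \eqref{eq:Gamma}, \eqref{eq:cov} and \eqref{eq:var}, we obtain
\[
\frac{cT}{\log^9T}\le\Cov\Bigl(F,\sum_t\widehat Y_t\Bigr)\le C\Var(F)^{1/2}\,T^{1-c_0/2}\le T^{1-c_0/2+o(1)} .
\]
This is false for large $T$, and the lemma follows.
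\end{proof}

\begin{thebibliography}{EKMS00}\small
\bibitem[AC15]{AC15} A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} 335, 2015.
\bibitem[BC98]{BC98} L. Bertini and N. Cancrini. The two-dimensional stochastic heat equation: renormalizing a multiplicative noise. \emph{J. Phys. A} 31, 1998.
\bibitem[BCC+26]{BCC26} Q. Berger, F. Caravenna, J. Clark, A. Dunlap, Y. Gu, Z. Liu, S. Nakajima, R. Sun, L.-C. Tsai, Z. Xie and N. Zygouras. The Critical 2D KPZ Process. arXiv:2610.31614.
\bibitem[BCK14]{BCK14} Y. Bakhtin, E. Cator and K. Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27, 2014.
\bibitem[BCT25]{BCT25} Q. Berger, F. Caravenna and N. Turchi. Strong disorder for Stochastic Heat Flow and 2D directed polymers. arXiv:2508.02478.
\bibitem[BG97]{BG97} L. Bertini and G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183, 1997.
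\bibitem[BK85]{BK85} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22, 1985.
\bibitem[BK18]{BK18} Y. Bakhtin and K. Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity} 31, 2018.
\bibitem[BL19]{BL19} Y. Bakhtin and L. Li. Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation. \emph{Comm. Pure Appl. Math.} 72, 2019.
\bibitem[Che23]{Che23} W.-K. Chen. A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. arXiv:2311.08351.
\bibitem[CM24]{CM24} J. Clark and B. Mian. Continuum polymer measures corresponding to the critical 2d stochastic heat flow. arXiv:2409.01510.
\bibitem[CSZ19]{CSZ19} F. Caravenna, R. Sun and N. Zygouras. On the moments of the $(2+1)$-dimensional directed polymer and stochastic heat equation in the critical window. \emph{Comm. Math. Phys.} 372, 2019.
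\bibitem[CSZ23]{CSZ23} F. Caravenna, R. Sun and N. Zygouras. The critical 2d Stochastic Heat Flow. \emph{Invent. Math.} 233, 2023.
\bibitem[CSZ25]{CSZ25} F. Caravenna, R. Sun and N. Zygouras. Singularity and regularity of the critical 2D Stochastic Heat Flow. arXiv:2504.06128.
\bibitem[CT25]{CT25} J. Clark and L.-C. Tsai. Conditional GMC within the stochastic heat flow. Preprint, 2025.
\bibitem[DGR21]{DGR21} A. Dunlap, C. Graham and L. Ryzhik. Stationary solutions to the stochastic Burgers equation on the line. \emph{Comm. Math. Phys.} 382, 2021.
\bibitem[EKMS00]{EKMS00} W. E, K. Khanin, A. Mazel and Ya. Sinai. Invariant measures for Burgers equation with stochastic forcing. \emph{Ann. of Math.} 151, 2000.
\bibitem[GQT21]{GQT21} Y. Gu, J. Quastel and L.-C. Tsai. Moments of the 2D SHE at criticality. \emph{Probab. Math. Phys.} 2, 2021.
\bibitem[HKN26]{HKN26} T. Hurth, K. Khanin and B. Navarro Lameda. On global solutions to the semidiscrete stochastic heat equation. arXiv:2605.23222.
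\bibitem[JRS22]{JRS22} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen. Ergodicity and synchronization of the Kardar--Parisi--Zhang equation. Preprint, 2022.
\bibitem[Jun22]{Jun22} S. Junk. New characterization of the weak disorder phase of directed polymers in bounded random environments. \emph{Comm. Math. Phys.} 389, 2022.
\bibitem[Kif97]{Kif97} Y. Kifer. The Burgers equation with a random force and a general model for directed polymers in random environments. \emph{Probab. Theory Related Fields} 108, 1997.
\bibitem[KM59]{KM59} S. Karlin and J. McGregor. Coincidence probabilities. \emph{Pacific J. Math.} 9, 1959.
\bibitem[KPZ86]{KPZ86} M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.
\bibitem[LX26]{LX26} Z. Liu and Z. Xie. Moments comparison inequalities for critical 2d stochastic heat flow, polymers and GMC. arXiv:2609.12820.
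\bibitem[Nak25]{Nak25} M. Nakashima. An upper bound for the lower tail of the mass of balls under the critical $2d$ stochastic heat flow. arXiv:2507.18080.
\bibitem[New95]{New95} C. M. Newman. A surface view of first-passage percolation. In \emph{Proceedings of the ICM (Z\"urich, 1994)}, Birkh\"auser, 1995.
\bibitem[NP95]{NP95} C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23, 1995.
\bibitem[Tsa24]{Tsa24} L.-C. Tsai. Stochastic heat flow by moments. arXiv:2410.14657.
\end{thebibliography}

\end{document}
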